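\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathfrak M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\bD}{\overline D}
\newcommand{\bfH}{\mathbf H}
\newcommand{\uH}{\underline{\mathbf H}}
\newcommand{\tH}{\widetilde{\underline{\mathbf H}}}
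\newcommand{\bfN}{\mathbf N}
\newcommand{\bfR}{\mathbf R}
\newcommand{\bfB}{\mathbf B}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Pre-canonical bases and non-middle perversities]{Pre-Canonical Bases and Intersection Cohomology of Non-Middle Perversity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the local intersection cohomology of Nakajima quiver varieties of type $ADE$ for two infinite families of Goresky--MacPherson perversities lying below the middle one. It vanishes in odd degrees, and its Betti numbers are graded multiplicities in Demazure flags of Weyl modules. The level of the Demazure modules determines the slope of the perversity. We deduce that the type $A$ pre-canonical bases of Libedinsky, Patimo and Plaza are the characters of intersection complexes of affine Schubert varieties for these perversities. We also show that level-restricted Kostka polynomials are intersection Poincar\'e polynomials, and that the corresponding Verlinde numbers are sums of intersection Betti numbers.
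\end{abstract}

\maketitle

\section{Introduction}

Many polynomials in representation theory record the local intersection cohomology of singular varieties. Lusztig proved this for Kostka--Foulkes polynomials, first with nilpotent orbit closures in type $A$~\cite{Lus81} and then with Schubert varieties in affine Grassmannians~\cite{Lus83}. For quiver varieties of type $ADE$, work of Nakajima~\cite{Nak01} and Kodera--Naoi~\cite{KN} gives the graded composition multiplicities of Weyl modules for current algebras.

These results concern the middle perversity. Goresky and MacPherson~\cite{GM} defined intersection cohomology for a whole range of perversities, each giving a topological invariant. Away from the middle, the intersection complexes are in general neither pure nor self-dual, and the decomposition theorem does not produce them. Thus the usual methods of computation do not apply. In this paper we compute infinitely many of these theories and find that they too have a representation-theoretic meaning.

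\subsection{Non-middle perversities}

For an integer $\ell\geq 1$, consider the following functions of the real codimension $k$:
\[
 \bar p_\ell(k)=\Big\lfloor \frac{\ell-1}{2\ell}\,k\Big\rfloor
 \qquad\text{and}\qquad
 p_\ell(k)=\Big\lceil \frac{\ell-1}{2\ell}\,k\Big\rceil-1 .
\]
We write $\IC^p(Y)$ for Deligne's intersection complex of perversity $p$ with complex coefficients, placed in degree $0$ on the open stratum of $Y$. The function $p_1=-1$ gives extension by zero. All the others are perversities in the sense of~\cite{GM}. In particular $\bar p_1$ is the zero perversity, and on a fixed complex variety both families reach the middle perversity for large $\ell$.

Let $\g$ be a simple Lie algebra of type $ADE$ with set of dominant weights $P^+$. We normalize the invariant form so that $|\alpha|^2=2$ for every root $\alpha$. For $\omega\in P^+$, Nakajima's affine quiver variety $X=\M_0(\omega)$ has strata $X_\mu$ indexed by the dominant weights $\mu\leq\omega$. The closure $\overline X_\mu$ is the union of the $X_\nu$ with $\nu\geq\mu$, and $X_\nu$ has complex codimension
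\[
 c(\mu,\nu)=|\nu|^2-|\mu|^2
\]
in it. For $\g=\mathfrak{sl}_r$ and $\omega=N\varpi_1$, the variety $X$ consists of the $N\times N$ matrices whose $r$-th power is zero. The stratum indexed by the transposed partition $\lambda'$ is then the orbit $\mathcal O_\lambda$ of Jordan type $\lambda$~\cite{Nak94}.

Each $\mu\in P^+$ determines graded modules for the current algebra $\g[t]$,
\[
 W(\mu)\twoheadrightarrow D_\ell(\mu)\twoheadrightarrow \bD_\ell(\mu)\twoheadrightarrow V(\mu).
\]
They are the local Weyl module, the Demazure module of level $\ell$, its quotient by all smaller $\g$-stable Demazure submodules, and the simple module. We call $\bD_\ell(\mu)$ a \emph{Demazure atom}. The graded characters of each family form a basis, and $[\,\cdot:\cdot\,]_q$ denotes a coefficient in such a basis. Our main result is the following.

\begin{introtheorem}\label{thmA}
Let $\mu\leq\nu\leq\omega$ be dominant, let $x\in X_\nu$ and set $c=c(\mu,\nu)$. For every $\ell\geq1$, the complexes $\IC^{p_\ell}(\overline X_\mu)$ and $\IC^{\bar p_\ell}(\overline X_\mu)$ have no cohomology sheaves in odd degrees, and
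\begin{align*}
 \sum_d \dim \cH_x^{c-2d}\,\IC^{p_\ell}(\overline X_\mu)\;q^d&=[W(\nu):D_\ell(\mu)]_q,\\
 \sum_d \dim \cH_x^{c-2d}\,\IC^{\bar p_\ell}(\overline X_\mu)\;q^d&=[W(\nu):\bD_\ell(\mu)]_q .
\end{align*}
\end{introtheorem}

The polynomials $[W(\nu):D_\ell(\mu)]_q$ count the layers of the Demazure flags constructed by Joseph~\cite{Jos06} and Naoi~\cite{Nao}. Kato~\cite{Kat} interpreted them algebraically through a BGG reciprocity at higher level. Theorem~\ref{thmA} shows that they are topological invariants of singularities. For large $\ell$ it reduces to the known formula for the middle perversity.

\subsection{Pre-canonical bases}

Let $\Phi$ be a root system of type $A_{n-1}$, and let $\{\bfH_\lambda\}$ and $\{\uH_\lambda\}$ be the standard and canonical bases of its spherical Hecke algebra. Let $\gamma\mapsto\tH_\gamma$ be the extension of $\lambda\mapsto\uH_\lambda$ to all weights that is alternating for the dot action of the Weyl group. Write $\Phi^{\geq i}$ for the set of roots of height at least $i$, and $\Sigma_I$ for the sum of the elements of $I$. Libedinsky, Patimo and Plaza~\cite{LPP} defined the \emph{pre-canonical bases}
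\[
 \bfN^i_\lambda=\sum_{I\subset\Phi^{\geq i}}(-q)^{|I|}\,\tH_{\lambda-\Sigma_I}\qquad(i\geq2).
\]
They proved that $\bfN^2_\lambda$ is the character of the constant sheaf on the Schubert variety $\overline{\mathrm{Gr}}_\lambda$ in the affine Grassmannian. For large $i$ one gets $\uH_\lambda$, the character of the middle intersection complex. We give a geometric meaning to all the bases in between.

\begin{introtheorem}\label{thmB}
For every $\ell\geq1$ and every dominant $\lambda$, the complex $\IC^{\bar p_\ell}(\overline{\mathrm{Gr}}_\lambda)$ has no cohomology sheaves in odd degrees, and its character is $\bfN^{\ell+1}_\lambda$. That is, writing $\cH_\mu$ for stalk cohomology on $\mathrm{Gr}_\mu$,
\[
 \bfN^{\ell+1}_\lambda=\sum_{\mu\leq\lambda}\sum_k \dim\cH^{2k}_\mu\,\IC^{\bar p_\ell}(\overline{\mathrm{Gr}}_\lambda)\;q^{\hgt(\lambda-\mu)-k}\,\bfH_\mu .
\]
\end{introtheorem}

It was conjectured in~\cite{LPP} that $\bfN^{i+1}_\lambda$ expands positively in the $\bfN^i_\mu$. Plaza and Sagurie~\cite{PS} proved this by a combinatorial algorithm. Theorems~\ref{thmA} and~\ref{thmB} place their result in a statement about all quiver varieties of type $ADE$, which we deduce from a known property of Demazure crystals.

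\begin{introtheorem}\label{thmC}
Let $\mathsf P_\ell$ be the matrix whose $(\nu,\mu)$ entry is the stalk polynomial of $\IC^{\bar p_\ell}(\overline X_\mu)$ in Theorem~\ref{thmA}. Then $\mathsf P_\ell^{-1}\mathsf P_{\ell+1}$ has entries in $\Z_{\geq0}[q]$.
\end{introtheorem}

Let us describe the proof of Theorem~\ref{thmA}. We resolve $\IC^p$, or rather its dual, by pure complexes. The differentials of this resolution come from $U(\g[t])$, so the resolution can be paired with $\g[t]$-modules. Pairing with a Weyl module computes a stalk of $\IC^p$. We then estimate the pairing with $D_\ell(\nu)$ in two ways. A Demazure flag of $W(\nu)$ bounds its degrees from below, and a composition series bounds them from above. For $\nu\neq\mu$ the bounds leave room for one degree only, and they force opposite parities on it.

\subsection{An illustrative example}

Let $\lambda=(2,2,2,0,0,0)$. The variety $\overline{\mathcal O}_\lambda$ consists of the $6\times6$ matrices of square zero. It is the quiver variety for $\g=\mathfrak{sl}_2$ and $\omega=6\varpi_1$, and its strata have codimensions $0,2,8,18$. The stalk polynomials are as follows.
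\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
 &(2^3)&(2^2,1^2)&(2,1^4)&(1^6)\\ \hline
\bar p_1&1&q&q^4&q^9\\
\bar p_2&1&q&q^2+q^4&q^5+q^6+q^7+q^9\\
\bar p_\ell,\ \ell\geq3&1&q&q^2+q^4&q^3+q^5+q^6+q^7+q^9
\end{array}
\]
The last row consists of Kostka--Foulkes polynomials. Expanding the definition gives $\bfN^3_\lambda=\uH_\lambda-q^3\,\uH_{(1^6)}$, which agrees with the second row. The missing monomial $q^3$ is a class of degree $12$ at the origin, where $\bar p_2$ allows only degrees up to $9$.

\subsection{Conformal blocks}

At $q=1$ the last column above reads $1,4,5$. These are the numbers of Dyck paths of length $6$ and height at most $\ell$, so they are dimensions of spaces of conformal blocks for $\mathfrak{sl}_2$ at level $\ell$. This is a general phenomenon. Let $\theta$ be the highest root of $\g$ and let $P^+_\ell=\{\mu\in P^+\mid(\mu,\theta)\leq\ell\}$. The Verlinde ring of level $\ell$ is a quotient of the representation ring of $\g$, with basis $\{[V(\mu)]\mid\mu\in P_\ell^+\}$.

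\begin{introtheorem}\label{thmD}
Let $\mu\in P^+_\ell$ with $\mu\leq\omega$. Then
\[
 \sum_d\dim\IH_{\bar p_\ell}^{\,\dim X_\mu-2d}(\overline X_\mu)\;q^d
\]
is the level-restricted Kostka polynomial \eqref{eq:restricted}. In particular, the total dimension of $\IH^\bullet_{\bar p_\ell}(\overline X_\mu)$ is the coefficient of $[V(\mu)]$ in the image of $W(\omega)$ in the Verlinde ring of level $\ell$.
\end{introtheorem}

For instance, for the variety of $2m\times2m$ matrices of square zero, the total dimension is $2^{m-1}$ for $\bar p_2$ and the Fibonacci number $F_{2m-1}$ for $\bar p_3$. For the middle perversity it is the Catalan number. A relation between level-restricted Kostka polynomials and Demazure flags already appears in~\cite{Kat}. What Theorem~\ref{thmD} adds is their topological meaning.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} states the results we take from the literature. Section~\ref{sec:towards} prepares the proof of Theorem~\ref{thmA}, which is given in Section~\ref{sec:stalk}. Theorem~\ref{thmB} is proved in Section~\ref{sec:precan}, and Theorems~\ref{thmC} and~\ref{thmD} in Section~\ref{sec:pos}.

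\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and recall what we need about current algebras and quiver varieties.

\subsection{Weyl modules and Demazure modules}

Let $\g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ and let $U=U(\g[t])$, graded by the degree in $t$. All $U$-modules are graded and finite-dimensional, and $q^dN$ denotes $N$ with its grading raised by $d$.

Let $\hat\g$ be the untwisted affine Lie algebra, with Weyl group $\widehat W$, null root $\delta$ and basic weight $\Lambda_0$. Let $L(\Lambda)$ be an integrable highest weight module of level $\ell\geq 1$, with crystal $B(\Lambda)$. Denote by $\Xi(\Lambda)$ the set of weights $\xi\in\widehat W\Lambda$ of the form $\xi=\mu+\ell\Lambda_0+d\delta$ with $\mu\in P^+$. For such $\xi$, let $D_\xi\subset L(\Lambda)$ be the $U$-submodule generated by the $\xi$-weight line, and put
\[
 \bD_\xi=D_\xi\Big/\sum_{D_{\xi'}\subsetneq D_\xi}D_{\xi'} .
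\]
The $D_\xi$ are exactly the $\g$-stable Demazure submodules of $L(\Lambda)$. By definition $D_\xi=q^dD_\ell(\mu)$ and $\bD_\xi=q^d\bD_\ell(\mu)$. We use the following facts.

\begin{enumerate}[(D1)]
\item\label{D1} The module $D_\ell(\mu)$ is generated by a vector $v$ of weight $\mu$ and degree $0$, with defining relations
\[
 \mathfrak n[t]\,v=0,\qquad t\mathfrak h[t]\,v=0,\qquad (f_\alpha\otimes t^s)^{\max\{0,\,(\mu,\alpha)-\ell s\}+1}v=0
\]
for all positive roots $\alpha$ and all $s\geq0$. Moreover $W(\mu)\cong D_1(\mu)$. See \cite{FL,Nao}.
\item\label{D2} The module $D_\ell(\nu)$ has a filtration with layers of the form $q^dD_{\ell+1}(\mu)$ \cite{Jos06,Nao}; see also \cite{Kat}.
\item\label{D3} Every weight $\xi$ of $L(\Lambda)$ satisfies $|\xi|^2\leq|\Lambda|^2$, with equality exactly when $\xi\in\widehat W\Lambda$ \cite[Proposition 11.4]{Kac}.
\item\label{D4} Each $D_\xi$ is spanned by the global basis vectors indexed by a subset $B_\xi\subset B(\Lambda)$ \cite{Kas}. Each element of $B(\Lambda)$ lies in a unique smallest $B_\xi$, determined by the initial direction of its path \cite{Lit}.
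\end{enumerate}

Let $\overline B_\xi$ be the set of elements for which this smallest set is $B_\xi$. We call these sets \emph{cells}. They partition $B(\Lambda)$, and $\overline B_\xi$ indexes a basis of $\bD_\xi$. Adding the submodules $D_{\xi'}\subset D_\xi$ one at a time, smaller ones first, gives a filtration of $D_\xi$ whose layers are the $\bD_{\xi'}$, each occurring once.

\subsection{Quiver varieties}

Fix $\omega\in P^+$. From now on $\mu,\nu,\eta$ denote dominant weights that are at most $\omega$, unless stated otherwise. We refer to \cite{Nak94,Nak01} for the following facts; a summary is in \cite[Section 4]{KN}.

For each weight $\beta$ of $V(\omega)$ there is a smooth connected variety $\M(\beta)$ of even dimension $|\omega|^2-|\beta|^2$, with a projective semismall map $\pi:\M(\beta)\to X$. For dominant $\nu$, the image of $\M(\nu)$ is $\overline X_\nu$, and $\pi$ is an isomorphism over $X_\nu$. We put $d_\nu=\dim X_\nu$. A $\C^\times$-action preserves the strata and contracts $X$ to the point $X_\omega$. Along $X_\nu$, the map $\pi$ is locally a product whose transversal factor is the corresponding map for the highest weight $\nu$ \cite[Theorem 3.3.2]{Nak01}. In particular each fiber of $\pi$ is a projective variety that is a deformation retract of a smooth one. Its cohomology is therefore pure.

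Set
\[
 \cP_\beta=\pi_*\C_{\M(\beta)}[\dim\M(\beta)],\qquad \cP=\bigoplus_\beta\cP_\beta .
\]
This is a self-dual semisimple perverse sheaf. The algebra $\Ext^\bullet(\cP,\cP)$ is the Borel--Moore homology of $Z=\bigsqcup_{\beta,\beta'}\M(\beta)\times_X\M(\beta')$ under convolution \cite[Chapter 8]{CG}. For a complex $\cG$ constructible along the strata and a point $x\in X_\nu$, we normalize stalks and costalks by
\[
 S^k_\nu(\cG)=H^{k-d_\nu}(i_x^*\cG),\qquad C^k_\nu(\cG)=H^{k+d_\nu}(i_x^!\cG).
\]
Verdier duality gives $C^k_\nu(\mathbb D\cG)=S_\nu^{-k}(\cG)^*$. Both $S_\nu(\cP)$ and $C_\nu(\cP)$ are graded modules over $\Ext^\bullet(\cP,\cP)$.

\begin{enumerate}[(Q1)]
\item\label{Q1} There is an algebra homomorphism $\Psi:U\to\Ext^\bullet(\cP,\cP)$ that doubles degrees (\cite{Var}; see \cite[Theorem 4.3]{KN}). The Cartan subalgebra acts on $\cP_\beta$ by $\beta$. Up to a sign on each component of $Z$, the element $e_i\otimes t^r$ maps to the $r$-th power of the Chern class of the tautological line bundle on the Hecke correspondence, and $f_i\otimes t^r$ maps to the transposed class. For $r\geq1$, the element $h_i\otimes t^r$ maps to a nonzero multiple of $\sum_j(\alpha_i,\alpha_j)\ch_r(\mathcal V_j)$ on the diagonal, where the $\mathcal V_j$ are the tautological bundles.
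\item\label{Q2} We have $C_\nu(\cP)\cong W(\nu)$ as $U$-modules, with degree $d$ placed in cohomological degree $2d$. For $\nu=\omega$ this is \cite[Proposition 4.4 and Theorem 1.2]{KN}. The general case reduces to it by passing to a transversal slice; see \cite[Theorem 3.3.2 and Proposition 13.3.1]{Nak01}.
\item\label{Q3} The ring $H^\bullet(\M(\beta))$ is generated by the Chern classes of the $\mathcal V_j$ \cite{MN}.
\end{enumerate}

\section{Towards the stalk formula}\label{sec:towards}

In this section we prove degree bounds for Demazure flags. We then explain how to pair a mixed complex on $X$ with a $\g[t]$-module.

\subsection{Degree bounds}

\begin{definition}\label{def:system}
Let $\sigma>0$ be irrational. A \emph{$\sigma$-system} is a family of nonzero graded quotients $D(\nu)$ of the modules $W(\nu)$ with the following properties.
\begin{enumerate}[(S1)]
\item\label{S1} Each composition factor $q^dV(\eta)$ of the kernel of $D(\nu)\to V(\nu)$ has $\eta<\nu$ and $2d<\sigma c(\eta,\nu)$.
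\item\label{S2} The kernel of $W(\nu)\to D(\nu)$ has a filtration with layers $q^dD(\eta)$, where $\eta<\nu$ and $2d>\sigma c(\eta,\nu)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:systems}
Let $\ell\geq1$ and let $\varepsilon>0$ be a sufficiently small irrational number. The modules $D_\ell(\nu)$ form a $(1/\ell+\varepsilon)$-system, and the modules $\bD_\ell(\nu)$ form a $(1/\ell-\varepsilon)$-system.
\end{proposition}

\begin{proof}
Define the \emph{norm} of a vector of weight $\beta$ and degree $d$ to be $|\beta+\ell\Lambda_0+d\delta|^2=|\beta|^2+2\ell d$. The norm of a module $q^dD_\ell(\mu)$ or $q^d\bD_\ell(\mu)$ is that of its generator. Only finitely many numbers $c(\eta,\nu)$ occur. Hence, for Demazure modules, \ref{S1} asks for norm at most $|\nu|^2$ and \ref{S2} asks for norm greater than $|\nu|^2$. For atoms, \ref{S1} asks for norm less than $|\nu|^2$ and \ref{S2} asks for norm at least $|\nu|^2$. The conditions $\eta<\nu$ are automatic, since $\nu$ is the highest weight of $W(\nu)$ and has multiplicity one.

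By \ref{D3}, all vectors of $D_\ell(\nu)$ have norm at most $|\nu|^2$. A vector of dominant weight attaining the bound generates some $D_{\xi'}$, so it dies in $\bD_\ell(\nu)$ unless it is a multiple of the generator. This proves \ref{S1} in both cases.

Next, each operator appearing in the relations \ref{D1} strictly raises the norm of a vector of weight $\mu$. Indeed, $e_\alpha\otimes t^s$ raises it by $2(\mu,\alpha)+2+2\ell s$, and $h\otimes t^s$ by $2\ell s$. The operator $(f_\alpha\otimes t^s)^k$ raises it by $2k(k-(\mu,\alpha)+\ell s)$, which is positive for the exponent in \ref{D1}. We obtain the following property.
\begin{quote}
$(*)$ In any module, a vector of dominant weight $\mu$, degree $d$ and maximal norm generates a quotient of $q^dD_\ell(\mu)$.
\end{quote}

By \ref{D1} and \ref{D2}, the module $W(\nu)$ has a filtration with layers $q^dD_\ell(\mu)$. Suppose that the norm of one layer is at least the norm of the layer just below it. Then $(*)$ shows that the extension between them splits, so they can be interchanged. We may thus assume that the norms weakly decrease from bottom to top.

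The layers of norm at most $|\nu|^2$ now form a quotient $N$ of $W(\nu)$. One of them is $D_\ell(\nu)$, namely the layer containing the weight $\nu$. On the other hand, $N$ is generated by a vector of weight $\nu$ and maximal norm, so it is a quotient of $D_\ell(\nu)$ by $(*)$. Therefore $N=D_\ell(\nu)$, which proves \ref{S2} for Demazure modules.

Finally, each $D_\xi$ is filtered by atoms having the same norm as $D_\xi$. Refining the filtration of $W(\nu)$ in this way proves \ref{S2} for atoms.
\end{proof}

\subsection{Pure endomorphisms}

We use Saito's mixed Hodge modules~\cite{Sai}, and extend scalars from $\mathbb Q$ to $\C$ without comment. After Tate twists, $\cP$ underlies a pure Hodge module of weight $0$. Hence $\Ext^m(\cP,\cP)$ carries a mixed Hodge structure with weights at least $m$. Let $A^m$ be its subspace of weight $m$, which we call its \emph{pure part}. Then $A=\bigoplus_m A^m$ is a graded subalgebra.

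The next proof goes stratum by stratum, as is usual for convolution algebras; compare \cite{CG,Fuj}.

\begin{proposition}\label{prop:pure}
The cohomology sheaves of $\cP$ are constant on each stratum, and $\Psi(U)=A$.
\end{proposition}

\begin{proof}
By \ref{Q1} the generators of $U$ map to classes of algebraic cycles, so $\Psi(U)\subset A$. Also by \ref{Q1}, the image $\Psi(U)$ contains the projections onto the $\cP_\beta$ and is stable under transposition. Since the Cartan matrix is invertible, \ref{Q1} and \ref{Q3} show that it contains multiplication by any class in $H^\bullet(\M(\beta))$.

Let $i$ be the inclusion of $X_\nu$. We have $i^*\cP_\nu=i^!\cP_\nu=\C[d_\nu]$, and $C_\nu(\cP_\nu)$ is the highest weight line of $W(\nu)$. Choose monomials in the generators of $U$ that carry a highest weight vector to a basis of $W(\nu)$. They give morphisms $u_a:\cP_\nu[-m_a]\to\cP$, with transposes $u_a^t:\cP\to\cP_\nu[m_a]$. By \ref{Q2} and duality, these induce isomorphisms
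\begin{equation}\label{eq:split}
 \bigoplus_a\C[d_\nu-m_a]\xrightarrow{\ \sim\ }i^!\cP,\qquad
 i^*\cP\xrightarrow{\ \sim\ }\bigoplus_a\C[d_\nu+m_a].
\end{equation}
This proves the first assertion.

For a locally closed union of strata $Y$, put $E_Y=\Ext^\bullet(i_Y^*\cP,i_Y^!\cP)$. This is the Borel--Moore homology of the part of $Z$ over $Y$. It has weights at least $m$ in degree $m$, and we let $A_Y$ be its pure part. We prove by induction on the number of strata that, for closed $Y$, the image of $A_Y$ in $A$ lies in $\Psi(U)$.

Let $X_\nu$ be an open stratum of $Y$ and let $Y'=Y\setminus X_\nu$. By strictness of the weight filtration, the sequence
\[
 A_{Y'}\longrightarrow A_Y\longrightarrow A_{X_\nu}
\]
is exact. The $u_a$ are algebraic classes, so \eqref{eq:split} identifies $A_{X_\nu}$ with a sum, over pairs $(a,b)$, of copies of the pure part of $H^\bullet(X_\nu)$. The pure part of the cohomology of a smooth variety is the image of the cohomology of any smooth compactification. Since $X_\nu$ is open in the smooth variety $\M(\nu)$, every pure class on $X_\nu$ therefore extends to a pure class $\gamma$ on $\M(\nu)$.

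The elements $u_a\circ\gamma\circ u_b^t$ lie in $\Psi(U)$. They factor through $\cP_\nu$, which is supported on $Y$, so by adjunction they come from $A_Y$. Their restrictions span $A_{X_\nu}$. Thus they span $A_Y$ modulo the image of $A_{Y'}$, and the induction is complete. The case $Y=X$ is the second assertion.
\end{proof}

Let $\cL_\mu$ be the middle intersection complex of $\overline X_\mu$, shifted so as to be perverse and twisted so as to have weight $0$. By Proposition~\ref{prop:pure} and \ref{Q2},
\begin{equation}\label{eq:decomp}
 \cP\cong\bigoplus_\mu\cL_\mu\otimes V(\mu).
\end{equation}
In particular the stalks and costalks of $\cL_\mu$ are pure.

We regard $A$-modules as $U$-modules, with degree $d$ corresponding to cohomological degree $2d$. Since $\Psi$ is onto $A$, every $U$-subquotient of $W(\nu)$ is an $A$-module, and every $U$-linear map between such modules is $A$-linear. Thus the filtrations in Definition~\ref{def:system} are filtrations of $A$-modules.

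\subsection{Weight complexes}

Let $\mathcal T$ be the triangulated category of complexes on $X$ generated by the $\cL_\mu$. The following lemma is an instance of Bondarko's construction of pure functors~\cite{Bon}. We include the argument in the form we need.

\begin{lemma}\label{lem:pairing}
Let $\cG\in\mathcal T$ underlie a bounded complex of mixed Hodge modules. To each finite-dimensional graded $A$-module $N$ one can attach vector spaces $F^k(N)$, for $k\in\Z$, with the following properties.
\begin{enumerate}[(a)]
\item We have $F^k(q^dN)=F^{k-2d}(N)$.
\item An exact sequence $0\to N'\to N\to N''\to0$ gives a long exact sequence
\[
 \cdots\to F^k(N')\to F^k(N)\to F^k(N'')\to F^{k+1}(N')\to\cdots .
\]
\item For all $\nu$ we have $F^k(S_\nu(\cP))\cong S^k_\nu(\cG)$ and $F^k(W(\nu))\cong C_\nu^k(\cG)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the class of finite sums of objects $\cL_\eta\otimes H[-n]$, where $H$ is a polarizable Hodge structure of weight $n$. These complexes are pure of weight $0$. Hence $\Hom(Q',Q[j])=0$ for $Q,Q'\in\mathcal Q$ and $j>0$, in the derived category of mixed Hodge modules.

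A polarizable variation of Hodge structure with trivial monodromy is constant. So every simple subquotient of a cohomology module of $\cG$ has the form $\cL_\eta\otimes H$. It follows that $\cG$ is an iterated extension of objects $Q[-i]$ with $Q\in\mathcal Q$. By the vanishing above, a triangle $Q[-i]\to E\to Q'[-i']\to$ splits whenever $i\leq i'$. We can therefore reorder and merge the pieces into a finite tower of triangles
\[
 \cG_{i+1}\to\cG_i\to Q^i[-i]\to\qquad(Q^i\in\mathcal Q),
\]
with $\cG_i=0$ for $i\gg0$ and $\cG_i=\cG$ for $i\ll0$. The connecting maps give morphisms $Q^i\to Q^{i+1}$, and two consecutive ones compose to zero.

Let $e_\eta\in A^0$ be a projection of $\cP$ onto one copy of $\cL_\eta$. A morphism $\cL_\eta\otimes H[-n]\to\cL_{\eta'}\otimes H'[-n']$ defines a class of weight $0$ in $\Hom(H,H')\otimes\Ext^{n-n'}(\cL_\eta,\cL_{\eta'})$. This class lies in $\Hom(H,H')\otimes e_{\eta'}A^{n-n'}e_\eta$. Thus the rule
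\[
 \cL_\eta\otimes H[-n]\longmapsto (e_\eta N\otimes H)[-n]
\]
is an additive functor from $\mathcal Q$ to graded vector spaces, and it is exact in $N$. Apply it to $Q^\bullet$, and let $F^k(N)$ be the cohomology of the resulting complex in total degree $k$. Properties (a) and (b) are immediate.

For (c), the tower gives a spectral sequence $E_1^{i,j}=S^j_\nu(Q^i)\Rightarrow S^{i+j}_\nu(\cG)$ of mixed Hodge structures. Its first page is the complex defining $F^\bullet(S_\nu(\cP))$. Each row is pure, and different rows have different weights. So the sequence degenerates at $E_2$. The same argument applies to $C_\nu$, and we conclude by \ref{Q2}.
\end{proof}

\section{The stalk formula}\label{sec:stalk}

In this section we prove Theorem~\ref{thmA}. The argument works for an arbitrary $\sigma$-system.

\begin{theorem}\label{thm:stalk}
Let $\{D(\nu)\}$ be a $\sigma$-system and let $p(k)=\lfloor(1-\sigma)k/2\rfloor$. Then $\IC^p(\overline X_\mu)$ has no cohomology sheaves in odd degrees. For $\nu\geq\mu$ and $x\in X_\nu$ we have
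\[
 \sum_d\dim\cH_x^{c(\mu,\nu)-2d}\,\IC^p(\overline X_\mu)\;q^d=[W(\nu):D(\mu)]_q .
\]
\end{theorem}

\begin{proof}
Fix $\mu$ and write $c_\nu=c(\mu,\nu)$. These numbers are even, and $c_\nu=c_\eta+c(\eta,\nu)>c_\eta$ for $\eta<\nu$. We divide the proof into four steps.

\medskip\noindent\textbf{Step 1. The setup.}
Deligne's complex is built by adding one stratum at a time. If $j$ is the inclusion of the strata already treated and $i$ that of a new stratum $X_\nu$, the complex $\mathcal F$ is replaced by
\[
 \operatorname{Cone}\big(j_*\mathcal F\to i_*\tau_{>p(2c_\nu)}\,i^*j_*\mathcal F\big)[-1].
\]
On a stratum the truncation is a shifted perverse truncation. So this construction lifts to mixed Hodge modules.

By Proposition~\ref{prop:pure}, the category $\mathcal T$ is also generated by the extensions by zero of the constant sheaves on the strata. Thus it consists of the complexes whose cohomology sheaves are unipotent local systems on every stratum. It is stable under extension by zero, truncation on a stratum, and Verdier duality, hence also under $j_*$. Therefore Lemma~\ref{lem:pairing} applies to
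\[
 \cG=\mathbb D\big(\IC^p(\overline X_\mu)[d_\mu]\big).
\]

Let $\nu>\mu$. By construction, $i^*\IC^p$ lives in degrees at most $p(2c_\nu)$, and $i^!\IC^p$ lives in degrees at least $p(2c_\nu)+2$. Since $\sigma c_\nu$ is irrational, dualizing gives
\begin{equation}\label{eq:axioms}
 C^k_\nu(\cG)\neq0\ \Rightarrow\ k>\sigma c_\nu,\qquad\qquad
 S^k_\nu(\cG)\neq0\ \Rightarrow\ k<\sigma c_\nu-1 .
\end{equation}
For $\nu=\mu$ both spaces are $\C$ in degree $0$. For $\nu\not\geq\mu$ both vanish.

\medskip\noindent\textbf{Step 2. Simple modules.}
We claim that $F^\bullet(V(\nu))$ is zero if $\nu\not\geq\mu$, is $\C$ in degree $0$ if $\nu=\mu$, and lives in degrees $k<\sigma c_\nu-1$ if $\nu>\mu$.

We use induction on $\nu$ in the dominance order. By \ref{Q2} and duality, $S_\nu(\cP)$ lives in even degrees at most $0$. By \eqref{eq:decomp} we get an exact sequence
\[
 0\to V(\nu)\to S_\nu(\cP)\to S'\to0,
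\]
where the composition factors of $S'$ have the form $q^{-d}V(\eta)$ with $d\geq1$ and $\eta<\nu$.

If $\nu\not>\mu$, then $F^\bullet(S')=0$ by induction. Hence $F^\bullet(V(\nu))=S^\bullet_\nu(\cG)$, as required. If $\nu>\mu$, then by induction $F^\bullet(S')$ lives in degrees less than $\sigma c_\nu-2$. The claim follows from \eqref{eq:axioms} and the exact sequence
\[
 F^{k-1}(S')\to F^k(V(\nu))\to S^k_\nu(\cG).
\]

\medskip\noindent\textbf{Step 3. The modules of the system.}
We claim that $F^\bullet(D(\mu))$ is $\C$ in degree $0$, and that $F^\bullet(D(\nu))=0$ for $\nu\neq\mu$.

For $\nu\not>\mu$ this follows from Step 2. Let $\nu>\mu$, assume the claim for all $\eta<\nu$, and suppose that $F^k(D(\nu))\neq0$.

Let $K$ be the kernel of $W(\nu)\to D(\nu)$. By \ref{S2} and induction, $F^\bullet(K)$ lives in even degrees greater than $\sigma c_\nu$. We have an exact sequence
\[
 C^k_\nu(\cG)\to F^k(D(\nu))\to F^{k+1}(K).
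\]
Together with \eqref{eq:axioms}, it shows that
\begin{equation}\label{eq:lower}
 k>\sigma c_\nu,\qquad\text{or}\qquad k\text{ is odd and }k>\sigma c_\nu-1 .
\end{equation}

On the other hand, $F^k(q^dV(\eta))\neq0$ for some composition factor $q^dV(\eta)$ of $D(\nu)$. By Step 2 we have $\eta\geq\mu$. If $\eta=\mu$, then $k=2d$, and $2d<\sigma c_\nu$ by \ref{S1}. If $\eta>\mu$, then Step 2 and \ref{S1} give
\[
 k<2d+\sigma c_\eta-1\leq\sigma c(\eta,\nu)+\sigma c_\eta-1=\sigma c_\nu-1 .
\]
This includes the factor $V(\nu)$, for which $d=0$. Hence
\begin{equation}\label{eq:upper}
 k<\sigma c_\nu-1,\qquad\text{or}\qquad k\text{ is even and }k<\sigma c_\nu .
\end{equation}
Conditions \eqref{eq:lower} and \eqref{eq:upper} are incompatible, which proves the claim.

\medskip\noindent\textbf{Step 4. Weyl modules.}
Apply $F^\bullet$ to the filtration of $W(\nu)$ given by \ref{S2}. By Step 3, a layer $q^dD(\mu)$ contributes $\C$ in degree $2d$, and the other layers contribute nothing. All connecting maps vanish by parity. So $C^k_\nu(\cG)=0$ for odd $k$, and
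\[
 \sum_d\dim C^{2d}_\nu(\cG)\,q^d=[W(\nu):D(\mu)]_q .
\]
Finally, $C^k_\nu(\cG)$ is dual to $\cH^{c_\nu-k}_x\,\IC^p(\overline X_\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For small $\varepsilon$ and each of the finitely many codimensions $c>0$ that occur,
\[
 \lfloor(1-1/\ell-\varepsilon)c\rfloor=p_\ell(2c)\qquad\text{and}\qquad
 \lfloor(1-1/\ell+\varepsilon)c\rfloor=\bar p_\ell(2c).
\]
Now combine Proposition~\ref{prop:systems} and Theorem~\ref{thm:stalk}.
\end{proof}

\section{Pre-canonical bases}\label{sec:precan}

In this section we prove Theorem~\ref{thmB}. We first show that $\bfN^{\ell+1}_\lambda$ satisfies two opposite degree bounds, one in the standard basis and one in the canonical basis. These bounds characterize it.

Here $\lambda,\mu,\eta$ denote dominant weights of $GL_n$, that is, weakly decreasing elements of $\Z^n$.

\begin{lemma}\label{lem:standard}
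The element $\bfN^{\ell+1}_\lambda$ is a $\Z$-linear combination of terms $q^d\bfH_\mu$ with $\hgt(\lambda-\mu)\leq\ell d$.
\end{lemma}

\begin{proof}
For any weight $\gamma$, put $\bfR_\gamma=\sum_{I\subset\Phi^+}(-q)^{|I|}\tH_{\gamma-\Sigma_I}$. If $\gamma$ is dominant, then $\bfR_\gamma\in\Z[q]\,\bfH_\gamma$ by \cite[Theorem 1.2]{LPP}.

Let $\alpha$ be a simple root. The product $(1-qe^{\alpha})\prod_{\beta\in\Phi^+}(1-qe^{-\beta})$ is invariant under $s_\alpha$. Hence $\bfR_\gamma-q\bfR_{\gamma+\alpha}$ changes sign when $\gamma$ is replaced by $s_\alpha\cdot\gamma$. If $(\gamma,\alpha)=-k<0$, this gives the usual Hall--Littlewood straightening rule
\[
 \bfR_\gamma=\begin{cases}
 q\bfR_{\gamma+\alpha},&\text{if }k=1;\\
 q\bfR_{\gamma+\alpha}-\bfR_{\gamma+(k-1)\alpha}+q\bfR_{\gamma+k\alpha},&\text{if }k\geq2.
 \end{cases}
\]
The weights on the right are larger than $\gamma$ and lie in the convex hull of its Weyl group orbit. So the rule terminates, and $\bfR_\gamma\in\sum_{\mu\geq\gamma}\Z[q]\,\bfH_\mu$.

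As a power series in $q$, we have $\bfN^{\ell+1}_\lambda=\sum_Jq^{|J|}\bfR_{\lambda-\Sigma_J}$, where $J$ runs over finite multisets of positive roots of height at most $\ell$. A term $q^d\bfH_\mu$ coming from $J$ satisfies $\hgt(\lambda-\mu)\leq\hgt(\Sigma_J)\leq\ell|J|\leq\ell d$.
\end{proof}

\begin{lemma}\label{lem:canonical}
The element $\bfN^{\ell+1}_\lambda-\uH_\lambda$ is a $\Z$-linear combination of terms $q^d\uH_\mu$ with $\hgt(\lambda-\mu)>\ell d$.
\end{lemma}

\begin{proof}
Define a $\Z[q]$-linear map on Laurent polynomials by $\mathcal A(x^y)=\tH_{(y_1+1,\dots,y_n+n)}$. It is alternating in $x_1,\dots,x_n$. Put $y^0_i=\lambda_i-i$. Then
\[
 \bfN^{\ell+1}_\lambda=\mathcal A\big(x^{y^0}g_1g_2\cdots g_n\big),\qquad
 g_a=\prod_{i\leq a}\Big(1-q\,\frac{x_{a+\ell+1}}{x_i}\Big),
\]
where $g_a=1$ if $a+\ell+1>n$. The product $g_a\cdots g_n$ is symmetric in $x_1,\dots,x_a$. We may therefore expand in stages $a=1,\dots,n$, doing the following to each monomial $x^y$ at stage $a$.
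\begin{enumerate}[(i)]
\item Sort $y_1,\dots,y_a$ into decreasing order, at the cost of a sign.
\item Choose a term of $g_a$. This lowers some $k_a$ of the entries $y_1,\dots,y_a$ by one, adds $k_a$ to $y_{a+\ell+1}$, and multiplies by $(-q)^{k_a}$.
\end{enumerate}
After either operation we discard the monomial if two of $y_1,\dots,y_a$ coincide, since it then contributes zero. So these entries are strictly decreasing at the end of stage $a$. A surviving sequence of choices contributes $\pm q^d\uH_\mu$ with $d=\sum_ak_a$. Moreover $\hgt(\lambda-\mu)$ is the total increase of the quantity $\langle y\rangle=\sum_i iy_i$. The sequence with $d=0$ gives $\uH_\lambda$. Assume from now on that $d>0$.

If (ii) lowers the entries indexed by $T\subset\{1,\dots,a\}$, it increases $\langle y\rangle$ by
\begin{equation}\label{eq:gain}
 \sum_{i\in T}(a+\ell+1-i)\geq\ell k_a+\binom{k_a+1}{2}.
\end{equation}

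Next we bound the effect of (i) at a stage $j$. Set $k=k_{j-\ell-1}$, with $k=0$ if $j\leq\ell+1$. When stage $j$ begins we have $y_j=y^0_j+k$. The entries $y_1,\dots,y_{j-1}$ are all at least $y^0_j$. This follows by induction on $j$, because each stage lowers an entry by at most one, while $y^0_{j+1}\leq y^0_j-1$. Sorting decreases $\langle y\rangle$ by the sum of the positive differences $y_j-y_i$ with $i<j$. These are distinct elements of $\{1,\dots,k\}$, so the decrease is at most $\binom{k+1}{2}$. Comparing with \eqref{eq:gain} gives $\hgt(\lambda-\mu)\geq\ell d$.

To see that the inequality is strict, let $a$ be the last stage with $k_a>0$ and let $j=a+\ell+1$. Since $\ell\geq1$, we have $k_{j-1}=0$. Hence, when stage $j$ begins, $y_1,\dots,y_{j-1}$ are all at least $y^0_{j-1}>y^0_j$. The difference $k_a$ does not occur, so the decrease at stage $j$ is less than $\binom{k_a+1}{2}$.
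\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
After adding a multiple of $(1^n)$, we may assume that $\lambda$ is a partition of some $N\geq1$. The same then holds for every $\mu\leq\lambda$. Consider the variety of lattices $L\subset\C[[t]]^n$ equipped with a linear isomorphism $\C[[t]]^n/L\cong\C^N$. It is a $GL_N$-torsor over a closed subvariety of the affine Grassmannian. It is also an open subset of the product of the nilpotent cone of $\mathfrak{gl}_N$ with $(\C^N)^n$. Under these two smooth maps, $\mathrm{Gr}_\mu$ and $\mathcal O_\mu$ have the same preimage; compare~\cite{Lus81}. Thus, for any perversity, the stalks of the intersection complexes of $\overline{\mathrm{Gr}}_\lambda$ and $\overline{\mathcal O}_\lambda$ at $\mu$ agree.

Take $\g=\mathfrak{sl}_r$ with $r\geq\max(2,\lambda_1)$, and $\omega=N\varpi_1$. Then $\mathcal O_\mu=X_{\mu'}$ for all $\mu\leq\lambda$, and
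\[
 c(\lambda',\mu')=\sum_i(\mu_i')^2-\sum_i(\lambda_i')^2=2\hgt(\lambda-\mu).
\]
Theorem~\ref{thmA} gives the vanishing in odd degrees. It also shows that the character of $\IC^{\bar p_\ell}(\overline{\mathrm{Gr}}_\lambda)$ is
\[
 \bfB_\lambda=\sum_{\mu\leq\lambda}[W(\mu'):\bD_\ell(\lambda')]_q\,\bfH_\mu .
\]
For the middle perversity, \cite{Lus83}, \ref{Q2} and \eqref{eq:decomp} give $\uH_\lambda=\sum_\mu[W(\mu'):V(\lambda')]_q\,\bfH_\mu$. Hence
\begin{equation}\label{eq:HinB}
 \uH_\lambda=\sum_{\eta\leq\lambda}[\bD_\ell(\eta'):V(\lambda')]_q\,\bfB_\eta .
\end{equation}

We now use Proposition~\ref{prop:systems}. By \ref{S2}, the element $\bfB_\lambda$ satisfies the bound of Lemma~\ref{lem:standard}. By \ref{S1}, each term $q^d\bfB_\eta$ of \eqref{eq:HinB} with $\eta\neq\lambda$ has $\hgt(\lambda-\eta)>\ell d$. This condition is preserved under products and inverses of unitriangular matrices. So $\bfB_\lambda$ also satisfies the bound of Lemma~\ref{lem:canonical}.

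Suppose that $\bfN^{\ell+1}_\lambda-\bfB_\lambda\neq0$. Choose $\mu$ maximal such that $\uH_\mu$ has a nonzero coefficient in this difference, and let $q^d$ occur in that coefficient. Then $\hgt(\lambda-\mu)>\ell d$. By maximality, $\bfH_\mu$ has the same coefficient in the standard expansion, so $\hgt(\lambda-\mu)\leq\ell d$. This contradiction proves the theorem.
\end{proof}

\section{Positivity and fusion}\label{sec:pos}

In this section we return to an arbitrary $\g$ of type $ADE$ and prove the two remaining theorems.

\subsection{Positivity}

We use the following theorem of Lakshmibai, Littelmann and Magyar~\cite{LLM} and of Joseph~\cite{Jos03}. Let $b_0$ be the highest weight element of $B(\Lambda_0)$ and let $B\subset B(\Lambda)$ be a Demazure crystal. Then $b_0\otimes B$ meets each connected component of $B(\Lambda_0)\otimes B(\Lambda)$ in a Demazure crystal or in the empty set.

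\begin{proof}[Proof of Theorem~\ref{thmC}]
By Theorem~\ref{thmA}, the $(\nu,\mu)$ entry of $\mathsf P_\ell^{-1}\mathsf P_{\ell+1}$ is $[\bD_\ell(\nu):\bD_{\ell+1}(\mu)]_q$.

Let $\Lambda$ have level $\ell$ and let $\xi\in\Xi(\Lambda)$. The set $b_0\otimes B_\xi$ is stable under the crystal operators of $\g$, so the Demazure crystals that constitute it are $\g$-stable. It is therefore a union of cells of level $\ell+1$. Since cells are disjoint, the same holds for
\[
 b_0\otimes\overline B_\xi=(b_0\otimes B_\xi)\setminus\bigcup_{B_{\xi'}\subsetneq B_\xi}(b_0\otimes B_{\xi'}).
\]
Taking characters proves the theorem.
\end{proof}

In type $A$, Theorem~\ref{thmB} turns this into
\[
 \bfN^{\ell+2}_\lambda=\sum_{\mu\leq\lambda}[\bD_\ell(\mu'):\bD_{\ell+1}(\lambda')]_q\;\bfN^{\ell+1}_\mu ,
\]
which recovers the positivity theorem of~\cite{PS}.

\subsection{Fusion}

Let $\rho$ and $\hat\rho$ be the finite and affine Weyl vectors, and let $h$ be the Coxeter number. Fix $\mu\in P^+_\ell$. For $\eta\in P^+$, put $s_\eta=\operatorname{sgn}(w)$ if some $w\in\widehat W$ satisfies
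\[
 \eta+\ell\Lambda_0+\hat\rho\equiv w(\mu+\ell\Lambda_0+\hat\rho)\pmod{\Z\delta},
\]
and put $s_\eta=0$ otherwise. The \emph{level-restricted Kostka polynomial} is
\begin{equation}\label{eq:restricted}
 K^{(\ell)}_{\omega,\mu}(q)=\sum_{\eta\in P^+}s_\eta\;q^{\frac{|\eta+\rho|^2-|\mu+\rho|^2}{2(\ell+h)}}\;[W(\omega):V(\eta)]_q .
\end{equation}
By the Kac--Walton formula \cite[Chapter 4]{Kum}, $s_\eta$ is the coefficient of $[V(\mu)]$ in the image of $V(\eta)$ in the Verlinde ring. So $K^{(\ell)}_{\omega,\mu}(1)$ is the corresponding coefficient for $W(\omega)$.

\begin{proof}[Proof of Theorem~\ref{thmD}]
The variety $\overline X_\mu$ is a cone, so its intersection cohomology is the stalk of the intersection complex at the vertex $X_\omega$. By Theorem~\ref{thmA}, it remains to show that $[W(\omega):\bD_\ell(\mu)]_q=K^{(\ell)}_{\omega,\mu}(q)$.

Identify $q$ with $e^\delta$, and put $J(f)=\sum_{w\in\widehat W}\operatorname{sgn}(w)\,w(e^{\hat\rho}f)$. The value $J(f)$ does not change when a Demazure operator is applied to $f$. By the Demazure character formula, $J(\ch D_\xi)=J(e^\Lambda)$ for all $\xi\in\Xi(\Lambda)$. The character of $D_\xi$ is the sum of those of the atoms $\bD_{\xi'}$ with $D_{\xi'}\subset D_\xi$, and $\xi'=\Lambda$ always occurs. By induction, $J(\ch\bD_\xi)=0$ for $\xi\neq\Lambda$.

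The weight $\eta+\ell\Lambda_0$ is dominant exactly when $\eta\in P^+_\ell$. Expanding the character of $W(\omega)$ first in atoms and then in simple modules, we obtain
\[
 \sum_{\eta\in P^+_\ell}[W(\omega):\bD_\ell(\eta)]_q\,J(e^{\eta+\ell\Lambda_0})
 =\sum_{\eta\in P^+}[W(\omega):V(\eta)]_q\,J(e^{\eta+\ell\Lambda_0}).
\]
Move each $\eta+\ell\Lambda_0+\hat\rho$ on the right into the dominant chamber. Invariance of the norm shows that this produces the power of $q$ in \eqref{eq:restricted}. Comparing the coefficients of $J(e^{\mu+\ell\Lambda_0})$ completes the proof.
\end{proof}

\end{document}
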